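\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{times,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title[Gaussian zero varieties]{Connectedness and spectrum of Gaussian zero varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the intrinsic geometry of the common zero variety $Z$ of $k<n$ independent Gaussian analytic functions of intensity $L$, in the unit ball of $\C^n$ or on a projective manifold. In the ball, $Z$ is connected for every $L>0$. As $L\to\infty$, each Laplace eigenvalue of $Z$ converges to $(n-k)/n$ times the corresponding eigenvalue of the ambient space. In the compact case the diameter stays bounded and the Cheeger constant stays bounded below. In particular, a random plane curve of degree $d$ has spectral gap $6-O(d^{-1+\eps})$, which is asymptotically the largest possible, and its hyperbolic metric has spectral gap $(3+o(1))/d$.
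\end{abstract}

\maketitle

\section*{Introduction}

Let $n\ge 2$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. The unit ball $\B_n\subset\C^n$ carries the invariant form $\omega=dd^c\varphi$, where $\varphi(z)=-\log(1-|z|^2)$. For $L>0$, the \emph{hyperbolic Gaussian analytic function} of \emph{intensity} $L$ is
\[
 f(z)=\sum_\alpha a_\alpha\left(\frac{\Gamma(L+|\alpha|)}{\alpha!\,\Gamma(L)}\right)^{1/2}z^\alpha ,
\]
with independent standard complex Gaussians $a_\alpha$. Its covariance kernel is $(1-z\cdot\bar w)^{-L}$. We regard $f$ as a section of the trivial line bundle with norm $\|f\|^2=|f|^2e^{-L\varphi}$. The automorphisms of the ball lift to isometries of this bundle, and they preserve the law of $f$.

We treat the compact model at the same time. Let $X$ be a compact connected complex manifold of dimension $n$, and let $\mathcal A$ be a Hermitian line bundle on $X$ with positive Chern form $\omega$. For a large integer $L$ put $f=c_L\sum_j a_je_j$, where $\{e_j\}$ is an $L^2$-orthonormal basis of $H^0(X,\mathcal A^L)$ and $c_L$ makes the average of $\E\|f\|^2$ over $X$ equal to $1$. For $X=\CP^n$ and $\mathcal A=\mathcal O(1)$ this is the Kostlan polynomial of degree $L$.

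From now on $X$ is either the ball or such a compact manifold, with the Riemannian metric whose K\"ahler form is $\pi\omega$. In this normalisation $\CP^n$ has diameter $\pi/2$ and first eigenvalue $4(n+1)$. Fix $1\le k<n$, let $F=(f_1,\dots,f_k)$ consist of independent copies of $f$, and set
\[
 Z=\{x\in X: F(x)=0\},\qquad m=n-k .
\]
By the theorems of Sard and Bertini, almost surely $F$ is transverse to zero, so that $Z$ is a complex submanifold of dimension $m$. We give it the induced metric.

The integration current $[Z]$ is well understood. As $L\to\infty$, $L^{-k}[Z]$ tends to $\omega^k$ \cite{SZ99}. For hypersurfaces of the ball, Buckley, Massaneda and Pridhnani \cite{BMP} determined the variance and the speed of large deviations in this limit. For compact manifolds see \cite{SZ10,SZZ}, and \cite{Guo} for central limit theorems in every codimension. The limit current, however, says little about $Z$ as a space. A slight smoothing of a union of $L$ random hyperplanes in $\CP^n$ has the same limit current, and it can be made as nearly disconnected as one likes. We show that the Gaussian variety reproduces the geometry of $X$ from the inside.

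Section 1 is about topology. An analytic hypersurface of the ball need not be connected, and $Z$ is very sparse when $L$ is small. Nevertheless the Lefschetz theorem holds at every intensity.

\begin{theorem}\label{lefschetz}
Let $X=\B_n$ and $L>0$. Almost surely $Z$ is non-empty and connected, and $\pi_j(Z)=0$ for $1\le j<m$. Consequently $Z$ is homotopy equivalent to a bouquet of $m$-spheres.
\end{theorem}

Section 2 contains the main result. We write $\lambda_0\le\lambda_1\le\cdots$ for the eigenvalues of $-\Delta$, with multiplicity. On a relatively compact open set we take the Dirichlet eigenvalues, defined by the min--max principle over compactly supported Lipschitz functions. An event holds \emph{with overwhelming probability} if, for every $A>0$, its probability is at least $1-L^{-A}$ when $L$ is large enough.

\begin{theorem}\label{spectrum}
Fix $j\ge0$ and $\eps>0$. The following hold with overwhelming probability.
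\begin{itemize}
\item[(a)] If $X$ is compact, then
\[
 \Bigl|\lambda_j(Z)-\frac mn\,\lambda_j(X)\Bigr|\le L^{-1+\eps}.
\]
\item[(b)] If $X=\B_n$ and $\Omega\Subset\B_n$ is a fixed domain with smooth boundary, then
\[
 \Bigl|\lambda_j(Z\cap\Omega)-\frac mn\,\lambda_j(\Omega)\Bigr|\le\eps .
\]
\end{itemize}
\end{theorem}

Bourguignon, Li and Yau \cite{BLY} proved that every $m$-dimensional complex submanifold of $\CP^n$ not contained in a hyperplane has $\lambda_1\le 4m(n+1)/n$. This number is the limit in (a), so random varieties have an asymptotically optimal spectral gap.

\begin{corollary}\label{gap}
If $X=\CP^n$, $\mathcal A=\mathcal O(1)$ and $\eps>0$, then with overwhelming probability
\[
 \frac{4m(n+1)}n-L^{-1+\eps}\le\lambda_1(Z)\le\frac{4m(n+1)}n .
\]
\end{corollary}

The study of $\lambda_1(Z)$ was begun by Ancona and Gayet, and theirs are the best earlier lower bounds that we know. They are exponentially small in a power of $L$ in general \cite{AG1}, and a negative power of $L$ for curves \cite{AG2}. For plane curves, Corollary~\ref{gap} gives $\lambda_1(Z)\to6$.

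In Section 3 we turn to the intrinsic distance $\dist_Z$ and to the Cheeger constant, which for a compact manifold is $h=\inf_u\|du\|_{L^1}/\min_{c\in\mathbb R}\|u-c\|_{L^1}$.

\begin{theorem}\label{metric}
There is $c=c(n)>0$ such that the following hold with overwhelming probability.
\begin{itemize}
\item[(a)] For all points $p,p'$ of $Z$ in a fixed compact subset of $X$,
\[
 \dist(p,p')\le\dist_Z(p,p')\le\sqrt{n/m}\,\dist(p,p')+L^{-c}.
\]
\item[(b)] If $X$ is compact, then $h(Z)\ge\frac mn\,h(X)-L^{-c}$.
\end{itemize}
\end{theorem}

Thus a random plane curve has diameter at most $\pi/\sqrt2+o(1)$. By contrast, the diameters of arbitrary plane curves are unbounded \cite{Bog}, and the upper bound in \cite{AG1}, valid for all smooth hypersurfaces, is $O(L^3)$. The earlier lower bound for the Cheeger constant of a random curve \cite{AG2} is a negative power of $L$. The order of magnitude in (b) is sharp, since $h(Z)\le2\sqrt{\lambda_1(Z)}$.

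Section 4 deals with curves. If $X$ is compact, $m=1$ and $L$ is large, then $Z$ has genus at least two and carries a unique conformal metric of curvature $-1$. Let $\lambda_j^{\rm hyp}(Z)$ be the eigenvalues of that metric.

\begin{theorem}\label{hyperbolic}
Let $X$ be compact and $m=1$. Fix $j\ge0$ and $\eps>0$. With overwhelming probability,
\[
 \Bigl|L\,\lambda_j^{\rm hyp}(Z)-\frac{\lambda_j(X)}{2n(n-1)}\Bigr|\le L^{-1/2+\eps}.
\]
\end{theorem}

So the small eigenvalues of this random hyperbolic surface recover the spectrum of the $2n$-dimensional manifold $X$. For plane curves of degree $L$ we get $\lambda_1^{\rm hyp}\sim3/L$.

The proofs rest on a Poincar\'e inequality on $Z$ that holds at every place, at a scale slightly above $L^{-1/2}$. Where $F$ is quantitatively transverse to zero, a local Lefschetz theorem joins all the sheets of $Z$. The points where transversality fails are few, and the sheets near them are controlled from a surrounding shell because $Z$ is minimal. This inequality loses a factor $L^\eps$. The loss is then removed by an integration by parts, which uses that the current $[Z]$ is closed.

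Several ingredients are borrowed. The Morse-theoretic approach to Lefschetz theorems is due to Andreotti--Frankel \cite{AF} and Bott \cite{Bott}, and our control of the flow at infinity resembles Broughton's tameness \cite{Br}. Centre-stable manifolds are used as in \cite{LSJR}. Quantitative transversality comes from Donaldson \cite{Do}. Good and bad regions are familiar from percolation \cite{Ba}, and spectra are compared through local averages in \cite{BIK}. The last step in the proof of Theorem~\ref{spectrum} is the classical Kato--Temple argument.

We close with notation. The symbols $C,c$ stand for positive constants, $B(x,\rho)$ for a geodesic ball in $X$, and $\nabla$ for the Chern or Levi-Civita connection. We use the measures
\[
 \mu=\omega^n\ \text{ on }X,\qquad \sigma=L^{-k}\omega^m|_Z\ \text{ on }Z ,
\]
which are constant multiples of the Riemannian volumes. Finally, $a\prec b$ means that, for every $\eps>0$, $a\le L^\eps b$ with overwhelming probability. If $a$ and $b$ depend on a point of a fixed compact set, or on functions or forms supported in it, the inequality is required to hold for all of them simultaneously.

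\section{Connectedness}

For a $k$-tuple $\alpha$ of complex linear forms on a tangent space, let
\[
 s(\alpha)=\min_{c\in\C^k,\ |c|=1}\Bigl|\sum_i c_i\alpha_i\Bigr|
\]
be its smallest singular value. The transversality of $F$ is measured by
\[
 T=\|F\|+L^{-1/2}s(\nabla F).
\]
The \emph{jet} of $f$ at $x$ is the vector $(f(x),L^{-1/2}\nabla f(x))\in\C^{n+1}$, written in unitary frames.

We need two lemmas, both of which are used again in Section 2. The first is deterministic.

\begin{lemma}\label{morse}
Let $B_0\Subset B_1$ be Euclidean balls in $\C^n$, and fix a Hermitian metric near $\overline{B_1}$. Let $F$ be a holomorphic map from a neighbourhood of $\overline{B_1}$ to $\C^k$, with regular value $0$ and zero set $Z$. Suppose that $|F|\le M$ on $B_0$, and that for some $\beta>0$ the following holds:
\begin{quote}
every path in $\{|F|\le2M\}$ from $B_0$ to $\partial B_1$ has length greater than $4M/\beta$ inside the set $\{s(dF)\ge\beta\}$.
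\end{quote}
Then $Z\cap\overline{B_1}\neq\emptyset$, and for $0\le j<m$ every continuous map $S^j\to Z\cap B_0$ is null-homotopic in $Z\cap\overline{B_1}$.
\end{lemma}

The second says that transversality seldom fails at several separated points.

\begin{lemma}\label{defects}
Let $B$ be a ball of radius $\rho\ge r$ in a fixed compact subset of $X$, and let $N\ge1$. Assume that, for any $N$ points of $B$ at mutual distances at least $r$, the covariance matrix of the jets of $f$ has its eigenvalues in $[C_0^{-1},C_0]$. Let $\delta,\Lambda>0$ satisfy $\delta/\Lambda\le r/2$. Consider the event that $T$ is $\Lambda$-Lipschitz on $B$ and $T\le\delta$ at some $N$ points of $B$ with mutual distances at least $2r$. Its probability is at most
\[
 C\bigl(\rho^{2n}\Lambda^{2n}\delta^2\bigr)^N,
\]
where $C$ depends only on $N$, $C_0$ and the compact set.
\end{lemma}

We first deduce the theorem from them.

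\begin{proof}[Proof of Theorem~\ref{lefschetz}]
Here constants may depend on $L$. Fix an integer $N>2n/L$ and put $\rho=2N+1$. For a positive integer $M$ let
\[
 E_M=\{z\in\B_n: |F(z)|\le2M,\ s(dF(z))\le1\}.
\]
Since $\nabla F=dF-LF\,\partial\varphi$ and $|\partial\varphi|\le1$, we have $T\le C_M(1-|z|^2)^{L/2}$ on $E_M$. Let $x$ run through a maximal $1$-separated subset of $\B_n$. On $E_M\cap B(x,\rho+1)$ we get
\[
 T\le\delta_x:=C_M'(1-|x|^2)^{L/2}.
\]

The law of $T$ is invariant, so to estimate probabilities we may move $x$ to the origin. The jets of $f$ at distinct points have a non-degenerate covariance, because polynomials interpolate arbitrary jets. By compactness this is uniform over $N$-tuples in $B(0,\rho+1)$ with mutual distances at least $1/2$. By Cauchy's estimates, the Lipschitz constant of $T$ on this ball has finite moments of all orders. Apply Lemma~\ref{defects} with $r=1/2$ and $\Lambda=\delta_x^{-1/(2n)}$. It shows that $E_M\cap B(x,\rho+1)$ contains $N$ points at mutual distances at least $1$ with probability $O(\delta_x^N)$.

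These probabilities are summable in $x$, because $NL/2>n$. Hence almost surely, for every $M$ and every $y$ close enough to the unit sphere, $E_M\cap B(y,\rho)$ is covered by $N$ balls of radius $1$. The function $\dist(y,\cdot)$ maps these balls to a set of measure at most $2N$. So a path from $y$ to $\partial B(y,\rho)$ has length at least $1$ outside $E_M$.

Now let $B_0\Subset\B_n$ be a ball centred at the origin and choose $M\ge\sup_{B_0}|F|$. If the concentric ball $B_1\Subset\B_n$ is large enough, every path from $B_0$ to $\partial B_1$ crosses more than $4M$ disjoint shells of width $\rho$ in the region just described. The hypothesis of Lemma~\ref{morse} therefore holds with $\beta=1$ and the invariant metric. Since $B_0$ is arbitrary, $Z$ is non-empty and $(m-1)$-connected.

Finally, a Stein manifold of dimension $m$ has the homotopy type of a CW complex of dimension at most $m$ \cite{AF}. Such a complex, if $(m-1)$-connected, is homotopy equivalent to a bouquet of $m$-spheres.
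\end{proof}

\begin{proof}[Proof of Lemma~\ref{morse}]
Put $\psi=|F|e^{-\eta|z|^2}$. Take $\eta>0$ so small that on $\overline{B_1}$ we have $e^{-\eta|z|^2}\ge1/2$ and $2M\eta\,\bigl|d|z|^2\bigr|\le\beta/2$. Off $Z$ we have $\bigl|d|F|\bigr|\ge s(dF)$. Thus $|d\psi|\ge\beta/4$ wherever $0<|F|\le2M$ and $s(dF)\ge\beta$.

Consider a trajectory of the negative gradient flow of $\psi^2$ that starts in $B_0\setminus Z$. While it remains in $B_1$, it satisfies $|F|\le2M$ and $\int|d\psi|\,ds\le M$. Its length inside $\{s(dF)\ge\beta\}$ is then at most $4M/\beta$, so it never reaches $\partial B_1$. As $\psi^2$ is real-analytic, the trajectory converges to a critical point in $\overline{B_1}$, by \L ojasiewicz's theorem \cite{Lo}.

Let $\Sigma\subset B_0$ be the set of starting points whose limit is not in $Z$. In a neighbourhood of $Z\cap\overline{B_1}$ we have $|d\psi|\ge c$ off $Z$. A trajectory that comes close to $Z$ therefore converges to $Z$, with remaining length at most $\psi/c$. It follows that $B_0\setminus\Sigma$ is open and that the limit map
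\[
 P:B_0\setminus\Sigma\longrightarrow Z\cap\overline{B_1}
\]
is continuous. It is the identity on $Z\cap B_0$.

Next we show that $\Sigma$ is thin. Let $y\notin Z$ be a critical point. The Levi form of $\log|F|^2$ at $y$ vanishes on
\[
 V=\{v: dF(y)v\in\C F(y)\},\qquad\dim_\C V\ge m+1 .
\]
So the real Hessian $H$ of $\log\psi$ satisfies $H(v,v)+H(iv,iv)<0$ for $v\in V\setminus\{0\}$. If $H\ge0$ on a real subspace $W\subset V$, then $W\cap iW=\{0\}$. Hence $H$ has at least $m+1$ negative eigenvalues, and so does the Hessian of $\psi^2$.

By the centre-stable manifold theorem \cite[Theorem III.7]{Sh}, $y$ has a neighbourhood such that all points whose forward orbit stays in it lie on a $C^1$ submanifold of real codimension at least $m+1$. Countably many of these neighbourhoods cover the critical points off $Z$. Pulling back by the flow at integer times, we see that $\Sigma$ lies in a countable union of $C^1$ submanifolds of codimension at least $m+1$.

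In particular $B_0\setminus\Sigma\ne\emptyset$, which gives the first assertion. For the second, we may assume that the map $S^j\to Z\cap B_0$ is smooth, and extend it to a smooth map $G$ from the closed $(j+1)$-disc to $B_0$. Let $\chi$ be a smooth function on the disc, positive inside and zero on the boundary. Since $j+1<m+1$, the map $G+\chi v$ misses $\Sigma$ for almost every small $v\in\C^n$. Then $P\circ(G+\chi v)$ is the required null-homotopy.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{defects}]
Let $\alpha$ be a Gaussian $k\times n$ matrix with independent entries. If $s(\alpha)\le2\delta$, one of its rows lies within $2\sqrt k\,\delta$ of the span of the others. This has probability $O(\delta^{2(n-k+1)})$. The condition $\|F(x)\|\le2\delta$ contributes a further factor $O(\delta^{2k})$.

At $N$ points with mutual distances at least $r$, the joint density of the jets is bounded by a constant times a product of Gaussian densities. So $T\le2\delta$ at all of them with probability $O(\delta^{(2n+2)N})$.

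A maximal $(\delta/\Lambda)$-separated subset of $B$ has $O((\rho\Lambda/\delta)^{2n})$ points. On the event in question, $T\le2\delta$ at $N$ of them with mutual distances at least $r$. A union bound finishes the proof.
\end{proof}

\section{The spectrum}

From now on $L$ is large, everything takes place in a fixed compact subset of $X$, and
\[
 r=\frac{\log L}{\sqrt L},\qquad R=\frac{\log^2L}{\sqrt L}.
\]
Under $\prec$, the quantities $r$, $R$ and $L^{-1/2}$ are interchangeable. We use three standard facts.

\begin{itemize}
\item[(F1)] Each point is the centre of holomorphic coordinates $z$ and of a holomorphic frame, with uniform bounds, in which the metric is Euclidean up to $O(|z|)$ and $\|f\|^2=|f|^2e^{-L\varphi}$ with $\varphi=|z|^2+O(|z|^3)$.
\item[(F2)] For fixed $N$, the covariance matrix of the jets of $f$ at $N$ points with mutual distances at least $r$ tends uniformly to the identity.
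\item[(F3)] $\|F\|\prec1$, $\|\nabla F\|\prec L^{1/2}$ and $\|\nabla^2F\|\prec L$. In particular the Lipschitz constant of $T$ is $\prec L^{1/2}$.
\end{itemize}
In the ball, (F2) can be read off from the covariance kernel. In the compact case it follows from the $C^2$ expansion of the Bergman kernel on the diagonal \cite{Ze}, together with the bound $Ce^{-c\sqrt L\dist(x,y)}$ for the normalised kernel and its rescaled derivatives \cite{MM}. For (F3), the sub-mean inequality at scale $L^{-1/2}$ bounds $\sup\|F\|^p$ by $C_pL^n\int\|F\|^pd\mu$, the integral being over a slightly larger compact set. One then applies Markov's inequality with $p$ large, and Cauchy's estimates.

We begin with a local form of the equidistribution of $Z$.

\begin{lemma}\label{equi}
We have $\sigma(B(x,R))\prec R^{2n}$. Moreover, there is a random positive measure $\gamma$ with $\gamma(B(x,R))\prec L^{-1}R^{2n}$ such that, for all smooth compactly supported $2m$-forms $\alpha$,
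\[
 \Bigl|L^{-k}\int_Z\alpha-\int_X\alpha\wedge\omega^k\Bigr|\le C\int_X|\nabla^2\alpha|\,d\gamma .
\]
\end{lemma}

\begin{proof}
Let $Z_j=\{f_1=\dots=f_j=0\}$, with $Z_0=X$, and put
\[
 \sigma_j=L^{-j}\omega^{n-j}|_{Z_j},\qquad \gamma_j=L^{-1}\bigl|\log\|f_j\|^2\bigr|\,\sigma_{j-1}.
\]
The Poincar\'e--Lelong formula reads
\begin{equation}\label{PL}
 [Z_j]=L\,\omega\wedge[Z_{j-1}]+dd^c\bigl(\log\|f_j\|^2\,[Z_{j-1}]\bigr).
\end{equation}
Multiplying by $L^{-j}\omega^{k-j}$ and summing over $j$ gives the inequality, with $\gamma=\sum_j\gamma_j$. (Only the $(m,m)$ part of $\alpha$ contributes.)

The section $f_j$ is independent of $Z_{j-1}$, and $\log\|f_j(x)\|$ has uniformly bounded moments. By Minkowski's inequality, for every ball $B$ and every $p\ge1$,
\[
 \|\gamma_j(B)\|_{L^p(\mathbb P)}\le C_pL^{-1}\|\sigma_{j-1}(B)\|_{L^p(\mathbb P)} .
\]
Testing \eqref{PL} against $\omega^{n-j}$ times a cut-off function gives, for $R\le\rho\le CR$,
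\[
 \sigma_j(B(x,\rho))\le\sigma_{j-1}(B(x,2\rho))+C\rho^{-2}\gamma_j(B(x,2\rho)).
\]
Since $\rho^{-2}\le L$, induction on $j$ yields $\|\sigma_j(B(x,\rho))\|_{L^p(\mathbb P)}\le C_p\rho^{2n}$. Both bounds on balls now follow from Markov's inequality and a union bound over an $R$-net.
\end{proof}

Let $J$ be the complex structure, acting on real $1$-forms by $Jdx=dy$ for $z=x+iy$. For real $1$-forms $a,b$ on $X$, write $\langle a,b\rangle_Z$ for the inner product of their restrictions to $Z$. Then
\begin{equation}\label{wedge}
 a\wedge Jb\wedge\omega^{n-1}=\frac\pi n\langle a,b\rangle\,\omega^n\ \text{ on }X,\qquad
 a\wedge Jb\wedge\omega^{m-1}=\frac\pi m\langle a,b\rangle_Z\,\omega^m\ \text{ on }Z .
\end{equation}
This is the source of the factor $m/n$. Lemma~\ref{equi} gives, for smooth compactly supported $\phi$, $a$, $b$,
\begin{equation}\label{smooth}
\begin{aligned}
 \Bigl|\int\phi\,d\sigma-\int\phi\,d\mu\Bigr|&\prec L^{-1}\|\phi\|_{C^2},\\
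 \Bigl|\int\langle a,b\rangle_Z\,d\sigma-\frac mn\int\langle a,b\rangle\,d\mu\Bigr|&\prec L^{-1}\|a\|_{C^2}\|b\|_{C^2}.
\end{aligned}
\end{equation}

The heart of the matter is to replace one smooth factor in \eqref{smooth} by an arbitrary function on $Z$. Norms of functions on $Z$ are taken with respect to $\sigma$, and norms of functions on $X$ with respect to $\mu$.

\begin{lemma}\label{transfer}
There is a random linear map $u\mapsto U$, from Lipschitz functions on $Z$ to smooth functions on $X$, with the following properties. It enlarges supports by at most $3R$ and, when $X$ is compact, preserves constants with overwhelming probability. For $q\in\{1,2\}$, smooth functions $\phi$ and smooth $1$-forms $b$:
\begin{itemize}
\item[(a)] $\|dU\|_{L^q}\prec\|du\|_{L^q}$;
\item[(b)] $\bigl|\int|u|^qd\sigma-\int|U|^qd\mu\bigr|\prec L^{-1/2}\|u\|_{W^{1,q}}^q$;
\item[(c)] $\bigl|\int u\phi\,d\sigma-\int U\phi\,d\mu\bigr|\prec L^{-1/2}\|\phi\|_{C^2}\|u\|_{W^{1,1}}$;
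\item[(d)] $\bigl|\int\langle du,b\rangle_Z\,d\sigma-\frac mn\int\langle dU,b\rangle\,d\mu\bigr|\prec L^{-1/2}\|b\|_{C^3}\|u\|_{W^{1,1}}$;
\item[(e)] if $|du|\le1$, then $|dU|\prec1$ on $X$ and $|u-U|\prec L^{-1/2}$ on $Z$.
\end{itemize}
\end{lemma}

We postpone its proof and derive the main theorem.

\begin{proof}[Proof of Theorem~\ref{spectrum}]
In the compact case set $\Omega=X$. All assertions below hold with overwhelming probability, and the terms $o(1)$ are deterministic.

\emph{Upper bound.} Take a $(j+1)$-dimensional subspace of $C_c^\infty(\Omega)$ on which the Rayleigh quotient is at most $\lambda_j(\Omega)+\eps$, and restrict it to $Z$. By \eqref{smooth},
\[
 \lambda_j(Z\cap\Omega)\le\frac mn(\lambda_j(\Omega)+\eps)+o(1).
\]

\emph{Lower bound.} Let $\Omega'\Supset\Omega$ be a smooth relatively compact domain, and let $0\le\chi\le1$ be a function in $C_c^\infty(\Omega')$ equal to $1$ near $\overline\Omega$. In the compact case take $\Omega'=X$ and $\chi=1$. Let $\Pi$ be the spectral projection of $\Omega'$ onto the eigenvalues at most $L^\kappa$, where $\kappa=1/(4n+12)$.

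Choose a $(j+1)$-dimensional space of compactly supported Lipschitz functions on $Z\cap\Omega$ whose Rayleigh quotients are at most $\lambda_j(Z\cap\Omega)+1/L$. For $u$ in this space with $\|u\|_{L^2}=1$, the upper bound gives $\|u\|_{W^{1,2}}\le C$. Put $\phi=\Pi U$. By Lemma~\ref{transfer}(a),
\[
 \|U-\phi\|^2_{L^2}\le L^{-\kappa}\|dU\|_{L^2}^2\prec L^{-\kappa},
\]
so $\|\phi\|_{L^2}=1+o(1)$ by Lemma~\ref{transfer}(b). Elliptic regularity gives $\|\phi\|_{C^4}\le CL^{(n+3)\kappa}=CL^{1/4}$.

Now apply Lemma~\ref{transfer}(d) and \eqref{smooth} with $b=\chi\,d\phi$:
\begin{align*}
 \int|du|^2d\sigma&\ge2\int\langle du,b\rangle_Z\,d\sigma-\int|b|_Z^2\,d\sigma\\
 &\ge\frac mn\Bigl(2\int_{\Omega'}\langle dU,d\phi\rangle\,d\mu-\int_{\Omega'}|d\phi|^2d\mu\Bigr)-o(1)
 =\frac mn\int_{\Omega'}|d\phi|^2d\mu-o(1).
\end{align*}
The linear map $u\mapsto\phi$ is injective on our space, so the min--max principle gives
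\[
 \frac mn\,\lambda_j(\Omega')\le\lambda_j(Z\cap\Omega)+o(1).
\]
Since $\partial\Omega$ is smooth, $\lambda_j(\Omega')\to\lambda_j(\Omega)$ as $\Omega'$ shrinks to $\Omega$. This proves (b), and it proves (a) with $o(1)$ in place of $L^{-1+\eps}$.

\emph{The rate.} Let $X$ be compact. Let $E$ be the eigenspace of $\lambda_j(X)$ and put $\lambda=\frac mn\lambda_j(X)$. By what we have shown, exactly $\dim E$ eigenvalues of $Z$ are within $o(1)$ of $\lambda$, and $\lambda_j(Z)$ is one of them. The others are at distance at least $c$ from $\lambda$. Let $E_Z$ be the span of the eigenfunctions of the first group, and set
\[
 Q(u,v)=\int\bigl(\langle du,dv\rangle_Z-\lambda uv\bigr)\,d\sigma .
\]
Let $\phi\in E$ have norm $1$. By \eqref{smooth}, parts (c) and (d) of Lemma~\ref{transfer}, and the equation satisfied by $\phi$,
\begin{equation}\label{quasi}
 |Q(\phi,\phi)|\prec L^{-1},\qquad|Q(\phi,v)|\prec L^{-1/2}\|v\|_{W^{1,2}}\quad\bigl(v\in W^{1,2}(Z)\bigr).
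\end{equation}

Write $\phi|_Z=\phi'+\phi''$, with $\phi'\in E_Z$ and $\phi''=\sum t_iu_i$ a combination of the remaining orthonormal eigenfunctions. For $v=\sum\operatorname{sign}(\lambda_i(Z)-\lambda)\,t_iu_i$ we have
\[
 Q(\phi,v)=\sum|\lambda_i(Z)-\lambda|\,t_i^2\ge c\,\|\phi''\|_{W^{1,2}}^2 .
\]
So \eqref{quasi} gives $\|\phi''\|_{W^{1,2}}\prec L^{-1/2}$. Therefore $\|\phi'\|_{L^2}=1+o(1)$, the map $\phi\mapsto\phi'$ is a bijection from $E$ to $E_Z$, and
\[
 |Q(\phi',\phi')|=|Q(\phi,\phi)-Q(\phi'',\phi'')|\prec L^{-1}.
\]
Taking for $\phi'$ an eigenfunction with eigenvalue $\lambda_j(Z)$, we get $|\lambda_j(Z)-\lambda|\prec L^{-1}$.
\end{proof}

Lemma~\ref{transfer} depends on the following Poincar\'e inequality, which holds at all points simultaneously.

\begin{lemma}\label{poincare}
We have $R^{2n}\prec\sigma(B(x,R))$. Moreover, if $q\in\{1,2\}$, $u$ is Lipschitz on $Z$ and $u_x$ is its mean on $Z\cap B(x,R)$, then
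\[
 \int_{B(x,10R)}|u-u_x|^q\,d\sigma\prec R^q\int_{B(x,12R)}|du|^q\,d\sigma .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{transfer}]
Let $\{x_i\}$ be a maximal $R$-separated subset of $X$. Let $\{\theta_i\}$ be a partition of unity subordinate to the balls $B(x_i,2R)$, with $|\nabla^l\theta_i|\le CR^{-l}$ for $l\le2$. Write $u_i=u_{x_i}$, with the value $0$ if the ball misses $Z$, and define
\[
 U=\sum_iu_i\theta_i,\qquad G_i=\Bigl(R^{-2n}\int_{B(x_i,12R)}|du|^q\,d\sigma\Bigr)^{1/q}.
\]
By bounded overlap and the first part of Lemma~\ref{poincare},
\begin{equation}\label{sums}
 \sum_iR^{2n}G_i^q\le C\|du\|_{L^q}^q,\qquad\sum_iR^{2n}|u_i|^q\prec\|u\|_{L^q}^q .
\end{equation}
Lemma~\ref{poincare} also gives $|u_l-u_i|\prec RG_i$ whenever $\dist(x_l,x_i)\le3R$. Since $\sum\theta_l=1$, it follows that
\begin{equation}\label{cell}
 |U-u_i|+R|dU|+R^2|\nabla^2U|\prec RG_i\qquad\text{on }B(x_i,R).
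\end{equation}
These balls cover $X$, so we obtain (a). With Lemmas~\ref{equi} and~\ref{poincare} we also obtain
\begin{equation}\label{close}
 \|u-U\|_{L^q(\sigma)}\prec R\,\|du\|_{L^q}.
\end{equation}

(b) By \eqref{close}, we may replace $|u|^q$ by $|U|^q$ in the first integral. Put $V=\sum_l|u_l|^q\theta_l$. On $B(x_i,R)$,
\[
 \bigl|V-|U|^q\bigr|+R^2|\nabla^2V|\prec RG_i\,(|u_i|+RG_i)^{q-1}=:H_i .
\]
By \eqref{sums}, $\sum R^{2n}H_i\prec R\|u\|_{W^{1,q}}^q$. So we may replace $|U|^q$ by $V$ in both integrals. Lemma~\ref{equi}, applied to $V\omega^m$, bounds the remaining difference by $L^{-1}R^{-2}\sum R^{2n}H_i$, up to $\prec$. Since $L^{-1}R^{-2}\le1$, this proves (b).

(c), (d) Take $q=1$, and let $\alpha$ be a smooth $2m$-form. By \eqref{cell},
\[
 |\nabla^2(U\alpha)|\prec\|\alpha\|_{C^2}\,(|u_i|+G_i/R)\qquad\text{on }B(x_i,R).
\]
Lemma~\ref{equi}, \eqref{sums} and \eqref{close} then give
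\begin{equation}\label{forms}
 \Bigl|L^{-k}\int_Zu\,\alpha-\int_XU\alpha\wedge\omega^k\Bigr|\prec L^{-1/2}\|\alpha\|_{C^2}\|u\|_{W^{1,1}} .
\end{equation}
The choice $\alpha=\phi\,\omega^m$ is (c). For (d), take $\alpha=d(Jb)\wedge\omega^{m-1}$. By \eqref{wedge} and Stokes' theorem, on $Z$ and on $X$,
\[
 \int\langle du,b\rangle_Z\,d\sigma=-\frac m\pi L^{-k}\int_Zu\,\alpha,\qquad
 \int\langle dU,b\rangle\,d\mu=-\frac n\pi\int_XU\alpha\wedge\omega^k .
\]
So (d) follows from \eqref{forms}.

(e) Here $G_i\prec1$ by Lemma~\ref{equi}, and \eqref{cell} gives $|dU|\prec1$. Let $y\in Z\cap B(x_i,R)$, and let $B_Z$ be the intrinsic ball of radius $R$ about $y$. A complex submanifold of a K\"ahler manifold is minimal, so the monotonicity formula gives $\vol B_Z\ge cR^{2m}$. Hence $R^{2n}\prec\sigma(B_Z)$. Since $|u-u(y)|\le R$ on $B_Z$, Lemma~\ref{poincare} yields
\[
 |u(y)-u_i|\le R+\frac1{\sigma(B_Z)}\int_{B(x_i,2R)}|u-u_i|\,d\sigma\prec R .
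\]
Together with \eqref{cell}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{poincare}]
Fix $0<\eps<1/10$ and $A>0$, and put $\delta=L^{-\eps}$. Apply Lemma~\ref{defects} to a ball of radius $20R$, with $\Lambda=L^{1/2+\eps/(4n)}$. This is allowed by (F2), and it gives the bound $CL^{-\eps N}$. Polynomially many such balls suffice to contain every ball $B(x,12R)$. Using (F3), we can therefore choose $N=N(\eps,A)$ so that, with probability at least $1-L^{-A}$:
\begin{itemize}
\item $\|F\|\le L^\eps$;
\item for every $x$, the set $\{T\le\delta\}\cap B(x,12R)$ is covered by $N$ balls of radius $2r$.
\end{itemize}
We work on this event. Call a point $y$ \emph{regular} if $T>\delta$ on $B(y,70r)$, and put $\tau=L^{-1/2-3\eps}$.

\smallskip
\emph{Claim 1:} If $y$ is regular, then $Z\cap B(y,6r)\ne\emptyset$, and $Z\cap B(y,10r)$ lies in a single component of $Z\cap B(y,60r)$.

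\smallskip
\emph{Claim 2:} If $w\in Z$ and $T(w)>\delta$, there is an open set $D_w\subset Z$ with
\[
 Z\cap B(w,3\tau)\subset D_w\subset B(w,6\tau)
\]
which is $2$-bi-Lipschitz to a ball of radius $4\tau$ in $\C^m$. Moreover $\vol(Z\cap B(w,\tau))\ge c\tau^{2m}$.

\smallskip
Assume the claims and fix $x$. The radii $\rho<11R$ for which $\partial B(x,\rho)$ contains a non-regular point form a set of measure at most $144Nr$. This is less than $R/2$ for large $L$.

In particular $B(x,R/2)$ contains a regular point. The two claims then give
\[
 \sigma(B(x,R))\ge cL^{-k}\tau^{2m}=cL^{-n-6m\eps},
\]
which proves the first assertion.

We can also choose $\rho\in(10R,11R)$ so that all points of the sphere $S=\partial B(x,\rho)$ are regular. Let $S_t$ denote the open $t$-neighbourhood of $S$. If $y,y'\in S$ and $\dist(y,y')\le r$, the balls $B(y,10r)$ and $B(y',10r)$ both contain the non-empty set $Z\cap B(y,6r)$. Since $S$ is connected, Claim 1 shows that $Z\cap S_{10r}$ lies in a single component $Y$ of $Z\cap S_{60r}$.

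In the next two paragraphs norms refer to the Riemannian volume of $Z$, and $G=\|du\|_{L^q(Z\cap B(x,12R))}$. Let $\{w_i\}$ be a maximal $\tau$-separated subset of $Y$ for the distance of $X$. It has at most $C(R/\tau)^{2n}\le L^{7n\eps}$ points. Let $c_i$ be the mean of $u$ on $D_{w_i}$. The Euclidean Poincar\'e inequality gives
\[
 \|u-c_i\|_{L^q(D_{w_i})}\le C\tau G .
\]
If $\dist(w_i,w_l)<2\tau$, then $D_{w_i}$ and $D_{w_l}$ both contain $Z\cap B(w_i,\tau)$, so $\tau^{2m/q}|c_i-c_l|\le C\tau G$. The connected set $Y$ is covered by the balls $B(w_i,\tau)$, so any two indices are joined by a chain of such pairs. Summing along the chains, and then over $i$, we get
\begin{equation}\label{shell}
 \|u-c_1\|_{L^q(Y)}\le CL^{14n\eps}\,\tau\,G .
\end{equation}

It remains to control $u$ inside $S$, where transversality may fail. Take coordinates $z$ centred at $x$. Because $Z$ is a complex submanifold and $|z|^2$ is strictly plurisubharmonic, $\Delta_Z|z|^2\ge c$. If $v$ is Lipschitz and compactly supported in $Z\cap B(x,12R)$, then
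\[
 c\int|v|^q\le\int|v|^q\,\Delta_Z|z|^2\le CR\int|v|^{q-1}|dv| ,
\]
and so $\|v\|_{L^q}\le CR\|dv\|_{L^q}$. Apply this to $v=\chi\,(u-c_1)$, where $\chi=1$ on $B(x,\rho)$, $\chi=0$ outside $B(x,\rho+r)$, and $|d\chi|\le1/r$. On $Z$, the differential $d\chi$ is supported in $Y$. By \eqref{shell},
\[
 \|u-c_1\|_{L^q(Z\cap B(x,10R))}\le CR\bigl(G+r^{-1}\|u-c_1\|_{L^q(Y)}\bigr)\le CL^{14n\eps}R\,G .
\]
Since $\eps$ and $A$ are arbitrary, this is the desired inequality with $c_1$ in place of $u_x$. Finally, $\sigma(B(x,10R))\prec\sigma(B(x,R))$ by Lemma~\ref{equi} and the first assertion, so $c_1$ may be replaced by $u_x$.

\smallskip
\emph{Proof of Claim 1.} Use the coordinates and frame of (F1) at $y$, in which $|F|=\|F\|e^{L\varphi/2}$. For $t\in\{r,10r\}$ let
\[
 B_0=\{|z|<2t\},\qquad B_1=\{|z|<5t\},\qquad M=L^\eps e^{3Lt^2}.
\]
Then $|F|\le M$ on $B_0$. On the shell $4t\le|z|\le5t$ we have $L\varphi/2\ge7Lt^2$. At a point of the shell where $|F|\le2M$, it follows that
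\[
 \|F\|\le2L^\eps e^{-4Lt^2}\le L^{-10},
\]
because $Lt^2\ge\log^2L$. Regularity then gives $s(\nabla F)\ge\delta\sqrt L/2$, in the Hermitian norm. Since $dF=\nabla F+LF\,\partial\varphi$, at such a point
\[
 s(dF)\ge\beta:=\tfrac14\,\delta\sqrt L\,e^{7Lt^2}.
\]
A path crossing the shell has length at least $t/2$ in it, which is much larger than $4M/\beta$. So Lemma~\ref{morse} applies. Since $B(y,t)\subset B_0$ and $\overline{B_1}\subset B(y,6t)$, the case $t=r$ gives the first statement and the case $t=10r$ gives the second.

\smallskip
\emph{Proof of Claim 2.} In the coordinates and frame of (F1) at $w$, we have $F(0)=0$ and $s(dF(0))\ge L^{1/2-\eps}$. By Cauchy's estimates, the second derivatives of $F$ are $O(L^{1+\eps})$ on $\{|z|\le L^{-1/2}\}$. Thus on $\{|z|\le10\tau\}$,
\[
 |dF-dF(0)|\le CL^{1/2-2\eps}=o\bigl(s(dF(0))\bigr).
\]
By the implicit function theorem, $Z$ is there a graph of slope $o(1)$ over its tangent plane at $w$. Take for $D_w$ the part lying over the ball of radius $4\tau$.
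\end{proof}

\section{Distances and isoperimetry}

Both parts of Theorem~\ref{metric} come from Lemma~\ref{transfer}(d), with suitable choices of the form $b$.

\begin{proof}[Proof of Theorem~\ref{metric}]
(a) The first inequality is trivial. Let $\ell_0$ be the diameter of the compact set, let $M=\sqrt{n/m}\,\ell_0+1$, and put
\[
 u=\max\{M-\dist_Z(p,\cdot),\,0\}.
\]
This function is supported in a fixed compact set, satisfies $|du|\le1$, and has $\|u\|_{W^{1,1}}\le C$ with overwhelming probability. Put $\eta=L^{-1/(4n+8)}$. We claim that, whenever $\ell=\dist(x,x')$ is below a fixed small constant,
\begin{equation}\label{lip}
 \bigl(|U(x)-U(x')|-\sqrt{n/m}\,\ell\bigr)_+\prec\eta .
\end{equation}

In geodesic normal coordinates at $x$, write $x'=\ell\xi$ with $\xi$ a unit vector. Regard $\xi$ as a constant vector field in these coordinates, with dual $1$-form $\xi^\flat$. Its length is $1+O(\eta)$ within distance $C\eta$ of the segment from $x$ to $x'$. Let $\rho_0\,d\mu$ be a smooth probability measure supported in $B(x,\eta)$, with $\|\rho_0\|_{C^3}\le C\eta^{-2n-3}$. Let $\rho_t\,d\mu$ be its translate by $t\xi$. Then
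\[
 \frac d{dt}\int U\rho_t\,d\mu=\int\langle dU,\rho_t\xi^\flat\rangle\,d\mu .
\]
By Lemma~\ref{transfer}(d), the right side differs from $\frac nm\int\langle du,\rho_t\xi^\flat\rangle_Z\,d\sigma$ by an amount $\prec L^{-1/2}\eta^{-2n-3}=\eta$. By the Cauchy--Schwarz inequality and $|du|\le1$,
\[
 \Bigl|\int\langle du,\rho_t\xi^\flat\rangle_Z\,d\sigma\Bigr|\le\Bigl(\int\rho_t\,d\sigma\Bigr)^{1/2}\Bigl(\int\rho_t\,|\xi^\flat|_Z^2\,d\sigma\Bigr)^{1/2}.
\]
By \eqref{smooth}, the last product is $\sqrt{m/n}$ up to an error $\prec\eta$.

Integrate over $0\le t\le\ell$. Since $|dU|\prec1$, the averages of $U$ against $\rho_0$ and $\rho_\ell$ differ from $U(x)$ and $U(x')$ by amounts $\prec\eta$. This proves \eqref{lip}.

Cut a minimising geodesic from $p$ to $p'$ into boundedly many short pieces. From \eqref{lip} and Lemma~\ref{transfer}(e) we get, for any fixed $c<1/(4n+8)$,
\[
 M-u(p')\le\sqrt{n/m}\,\dist(p,p')+L^{-c}<M .
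\]
Hence $u(p')>0$, and the left side equals $\dist_Z(p,p')$.

(b) Let $u$ be Lipschitz on $Z$, normalised so that $\|u\|_{L^1}=\min_c\|u-c\|_{L^1}=1$. We may assume that $\|du\|_{L^1}\le h(X)$, since otherwise the desired bound holds for $u$.

Let $P_t$ be the Hodge heat semigroup of $X$ on functions and on $1$-forms. It is self-adjoint and commutes with $d$. For $0<t\le1$ it satisfies the standard bounds
\[
 \|P_tU-U\|_{L^1}\le C\sqrt t\,\|dU\|_{L^1},\quad\|P_tb\|_\infty\le e^{Ct}\|b\|_\infty,\quad\|P_tb\|_{C^3}\le Ct^{-3/2}\|b\|_\infty .
\]
Take $t=L^{-1/4}$ and $\Phi=P_tU$. Lemma~\ref{transfer}(a) gives $\|\Phi-U\|_{L^1}\prec L^{-1/8}$. By Lemma~\ref{transfer}(d),
\[
 \|d\Phi\|_{L^1}=\sup_{\|b\|_\infty\le1}\int\langle dU,P_tb\rangle\,d\mu\le\frac nm\,\|du\|_{L^1}+L^{-1/9}
\]
with overwhelming probability. Let $a$ be a median of $\Phi$; it is bounded, because $\|\Phi\|_{L^1}\le C$. Applying Lemma~\ref{transfer}(b) to $u-a$, we obtain
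\[
 1\le\|u-a\|_{L^1}\le\|\Phi-a\|_{L^1}+L^{-1/9}\le\frac{n}{m\,h(X)}\,\|du\|_{L^1}+CL^{-1/9}.
\]
This is the stated bound.
\end{proof}

\section{The hyperbolic metric}

The Dirichlet integral of a curve is conformally invariant, so only the two area forms have to be compared.

\begin{proof}[Proof of Theorem~\ref{hyperbolic}]
Here $k=n-1$. Let $dA=\pi\omega|_Z$ be the induced area form and $e^{2w}dA$ the hyperbolic one. All integrals and norms below refer to $dA$. Put
\[
 \mathcal J=\|\nabla f_1\wedge\dots\wedge\nabla f_k\|,\qquad v=w+\log\mathcal J .
\]
Along $Z$, the wedge product is a nowhere vanishing holomorphic section of $K_Z^{-1}\otimes K_X\otimes\mathcal A^{kL}$. So, for the induced metric,
\[
 c_1(K_Z)=c_1(K_X)+kL\,\omega+dd^c\log\mathcal J^2\qquad\text{on }Z .
\]
Since the hyperbolic metric has curvature $-1$, its area form equals $2\pi\bigl(c_1(K_Z)+2\,dd^cw\bigr)$. Therefore
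\begin{equation}\label{liouville}
 e^{2w}=2kL+O(1)+\Delta_Zv .
\end{equation}

We first bound $v$. Fix $A>0$ and apply Lemma~\ref{defects} with $N=1$, $\Lambda=L$ and $\delta=L^{-n-A}$ to a finite cover of $X$ by balls. Together with (F3), this shows that $T\ge L^{-n-A}$ and $\|F\|\le L$ on $X$, with probability at least $1-L^{-A}$. On this event $|\log\mathcal J|\le C\log L$ on $Z$.

As in Claim 2, near each of its points $Z$ is then a graph over a disc of radius $L^{-C}$ in the tangent line. The Schwarz lemma gives $w\le C\log L$. At a minimum point of $v$, equation \eqref{liouville} gives $w\ge0$. Hence
\[
 |v|\le H:=C\log L\qquad\text{on }Z .
\]

By \eqref{liouville}, $\Delta_Zv\ge-CL$. Let $u$ be a smooth function on $Z$. Multiply this inequality by $u^2(v+H)$ and integrate by parts:
\[
 \|u\,dv\|_2^2\le CHL\,\|u\|_2^2+4H\,\|du\|_2\,\|u\,dv\|_2 .
\]
Thus $\|u\,dv\|_2\le CH\bigl(\sqrt L\,\|u\|_2+\|du\|_2\bigr)$. Now multiply \eqref{liouville} by $u^2$ and integrate by parts:
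\[
 \Bigl|\int u^2e^{2w}-2kL\int u^2\Bigr|\le C\|u\|_2^2+2\|du\|_2\|u\,dv\|_2\le CH\sqrt L\,\bigl(\|u\|_2^2+\|du\|_2^2\bigr).
\]
So the quadratic forms
\[
 \|du\|_2^2+\|u\|_2^2\qquad\text{and}\qquad\|du\|_2^2+\frac1{2kL}\int u^2e^{2w}
\]
agree up to a factor $1+O(H/\sqrt L)$. Apply the min--max principle to the quotient of $\|du\|_2^2$ by each of them. With $\lambda=\lambda_j(Z)$ and $\lambda'=2kL\,\lambda_j^{\rm hyp}(Z)$, it gives
\[
 \frac{\lambda'}{1+\lambda'}=\Bigl(1+O\bigl(H/\sqrt L\bigr)\Bigr)\frac\lambda{1+\lambda}.
\]
By Theorem~\ref{spectrum}(a), $|\lambda-\lambda_j(X)/n|\prec L^{-1}$, and the result follows.
\end{proof}

\end{document}
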